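\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}

\title{A power saving for the supnorm without Hecke operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a power saving for the supnorm of the highest weight component of \emph{every} harmonic form of large weight on a compact congruence hyperbolic $3$-manifold defined over an imaginary quadratic field. The form need not be an eigenfunction of any Hecke operator. On a compact congruence surface we show that a power saving for the $L^4$-norm of all eigenfunctions of finitely many Hecke operators is equivalent to a power saving for their multiplicities. Both results come from a bound for the supnorm of a localized vector in terms of the fourth root of the multiplicity. We also show that in dimension three an arbitrarily large finite number of Hecke operators can fail to force equidistribution or, in positive curvature, any saving at all.
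\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main Theorems}
An $L^2$-normalized Laplace eigenfunction $\phi$ of frequency $\lambda$ on a compact Riemannian manifold $M$ obeys H\"ormander's bound \cite{Ho}
\begin{equation}\label{hormander}
\|\phi\|_\infty\ll\lambda^{(\dim M-1)/2}.
\end{equation}
In negative curvature B\'erard \cite{Be} gains a factor $\sqrt{\log\lambda}$. Iwaniec and Sarnak \cite{IS} gain a power of $\lambda$ on arithmetic surfaces, provided that $\phi$ is an eigenfunction of the whole Hecke algebra. Jana \cite{J} showed that each member of a fixed finite set of Hecke operators is worth a further $\sqrt{\log\lambda}$. He asked whether a power can be saved in this situation, argued that amplification cannot do it, and pointed to the connection with multiplicities.

In this article we show that, for vectors localized in phase space, the Hecke hypothesis is needed only to bound the multiplicity. For cohomological forms on $3$-manifolds the multiplicity can be bounded by $p$-adic methods, and we obtain a power saving with no Hecke hypothesis.

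Let $B$ be a quaternion division algebra over a number field $F$ which splits at exactly one archimedean place $v_0$. Put
$$E=F_{v_0},\qquad \nu=[E:\R],\qquad \G=B^\times/F^\times,\qquad G=\mathrm{PSL}_2(E).$$
Let $U=\prod_{v\ne v_0}U_v$ be a compact open subgroup of $\G(\A^{v_0})$, and let $K$ be the standard maximal compact subgroup of $G$. Then
$$X=\G(F)\backslash\G(\A)/U$$
is a finite union of compact quotients of $G$, and $M=X/K$ is a compact hyperbolic orbifold of dimension $\nu+1$. Both carry invariant probability measures. Let $\P$ be a set, possibly empty, of \emph{good} primes, meaning primes $\p$ at which $B$ splits and $U_\p\cong\PGL_2(\mathcal O_\p)$. Each has a Hecke operator $T(\p)$. Implied constants may depend on $X$ and $\epsilon$.

Suppose first that $E=\C$. For $\ell\ge2$ let $\pi_\ell$ be the principal series of $G$ unitarily induced from $\diag(y,1)\mapsto(y/|y|)^\ell$. Its lowest $K$-type has dimension $2\ell+1$; let $v_\ell$ be a highest weight unit vector in it. A \emph{form of weight $\ell$} is a function $\psi=\iota(v_\ell)$, where $\iota\colon\pi_\ell\to L^2(X)$ is $G$-equivariant. These functions correspond bijectively to the harmonic $1$-forms on $M$ with values in the flat bundle $\Sym^{\ell-1}\otimes\overline{\Sym}{}^{\ell-1}$ (see \cite{BW}). The pointwise length of the harmonic form is proportional to
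$$\Psi(x)=\Big(\int_K|\psi(xk)|^2\,dk\Big)^{1/2}.$$
For $\|\psi\|_2=1$ the local bounds, which are attained by quasimodes, are $\|\psi\|_\infty\ll\ell$ and $\|\Psi\|_4\ll\ell^{1/4}$.

\begin{theorem}\label{thm1}
Let $F$ be imaginary quadratic. Every form $\psi$ of weight $\ell$ with $\|\psi\|_2=1$ satisfies
$$\|\psi\|_\infty\ll\ell^{3/4+\epsilon}\qquad\text{and}\qquad\|\Psi\|_4\ll\ell^{3/16+\epsilon}.$$
\end{theorem}

As for Maass forms, the classical dynamics here is the geodesic flow, and $\pi_\ell$ is not isolated in the tempered dual. To our knowledge Theorem \ref{thm1} is the first power saving of this kind which holds for every eigenfunction. (The saving in \cite{CL} concerns a regime in which the flow is horocyclic.)

The next theorem shows that the exponent $3/4$ cannot be lowered beyond $1/2$, even with many Hecke operators. It also shows that in general finitely many Hecke operators need not save even a logarithm.

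\begin{theorem}\label{thm2}
Let $r\ge0$ be any integer.
\begin{enumerate}
\item There are $X$ as in Theorem \ref{thm1} and a set $\P$ of $r$ good primes with the following property. For every large even $\ell$ there is a form $\psi$ of weight $\ell$ such that
$$\|\psi\|_2=1,\qquad\|\psi\|_\infty\asymp\ell^{1/2},\qquad T(\p)\psi=0\quad(\p\in\P).$$
As $\ell\to\infty$, all the mass of $\Psi^2$ concentrates on a finite union of closed totally geodesic surfaces.
\item There are an arithmetic quotient of the round $3$-sphere (possibly disconnected), attached to a totally definite quaternion algebra, and a set of $r$ good primes, such that \eqref{hormander} is sharp for a sequence of joint eigenfunctions of the Laplacian and of the Hecke operators at these primes.
\end{enumerate}
\end{theorem}

Now let $E=\R$, which includes the surfaces of \cite{J}. Here the local bound is Sogge's estimate $\|\phi\|_4\ll\lambda^{1/8}$.

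\begin{theorem}\label{thm3}
Consider a joint eigenspace in $L^2(M)$ of the Laplacian, with eigenvalue $\frac14+\lambda^2$ and $\lambda\ge2$, and of the $T(\p)$ with $\p\in\P$. Let $m\ge1$ be its dimension. Then, as $\phi$ ranges over its unit vectors,
$$\lambda^{1/8}\Big(\frac m\lambda\Big)^{1/2}\ll\max_\phi\|\phi\|_4\ll\lambda^{1/8+\epsilon}\Big(\frac m\lambda\Big)^{1/16}.$$
In particular, for a fixed $\P$, the bound $\|\phi\|_4\ll\lambda^{1/8-\delta}$ holds for some $\delta>0$ and all joint eigenfunctions if and only if $m\ll\lambda^{1-\delta'}$ holds for some $\delta'>0$ and all joint eigenspaces.
\end{theorem}

Theorems \ref{thm1} and \ref{thm3} have a common source. Write
$$n(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad\bar n(x)=\begin{pmatrix}1&\\x&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&\\&1\end{pmatrix}.$$
Let $\chi$ be a unitary character of $E^\times$. Then $\chi(e^s)=e^{i\langle\tau,s\rangle}$ for some $\tau\in E$, and we call $T=|\tau|$ the \emph{frequency} of $\chi$. Consider the operators
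$$T^{-1/2}Y\qquad\text{and}\qquad H-d\chi(H),$$
where $Y$ runs over fixed real bases of the Lie algebras of $\{n(x)\}$ and $\{\bar n(x)\}$, and $H$ over one of $\{a(y)\}$. A smooth vector $v$ in a unitary representation of $G$ is \emph{localized at $\chi$} if, for each $j\ge0$, every product of $j$ of these operators sends $v$ to a vector of norm at most $C_j$. The sequence $(C_j)$ is regarded as fixed. For such vectors the local bound is $T^{\nu/2}$.

\begin{theorem}\label{thm4}
Let $\pi$ be an irreducible unitary representation of $G$, and let $v\in\pi$ be localized at a character of frequency $T\ge2$. Let $\E\subset\mathrm{Hom}_G(\pi,L^2(X))$ be a joint eigenspace of the $T(\p)$, $\p\in\P$, of dimension $m\ge1$. Then, as $\iota$ ranges over the isometries in $\E$,
$$m^{1/2}\|v\|\le\max_\iota\|\iota(v)\|_\infty\ll m^{1/4}\,T^{\nu/4+\epsilon}.$$
\end{theorem}

\subsection{Remarks}
\begin{enumerate}
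\item We do not obtain an unconditional power saving for Maass forms when $\P$ is finite, so the question of \cite{J} remains open on surfaces. A saving for $\|\phi\|_\infty$ would imply $m\ll\lambda^{1-\delta}$ (see \cite{Sa}), whereas only logarithmic savings for $m$ are known. We prove the converse implication for $\|\phi\|_4$ and for the supnorm of localized vectors, but not for $\|\phi\|_\infty$. Likewise Theorem \ref{thm1} gives no saving for $\|\Psi\|_\infty$.
\item We prove Theorem \ref{thm4} by realizing a spectral fourth moment as the norm of a theta function. This method, and the use of the divisor bound in Lemma \ref{count}, come from Khayutin--Steiner \cite{KS} and Khayutin--Nelson--Steiner \cite{KNS}. By a related fourth moment, Blomer, Harcos, Maga and Mili\'cevi\'c \cite{BHMM} obtained $\psi\ll\ell^{1/2+\epsilon}$ for Hecke eigenforms on compact subsets of $\SL_2(\mathbb Z[i])\backslash\SL_2(\C)$. Note that expanding an arbitrary form in a Hecke basis and applying such a bound term by term only recovers the local bound. Our additions are the treatment of arbitrary localized vectors, for which there is no explicit kernel, and the use of the moment against the multiplicity. Localized vectors are borrowed from \cite{NV}; see also \cite{AT}.
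\item The multiplicity bound behind Theorem \ref{thm1} is due to Fu \cite{Fu}; the first power saving was Marshall's \cite{Ma1}. This is the only place where $F$ has to be imaginary quadratic.
\item For eigenfunctions of the whole Hecke algebra, Theorem \ref{thm3} gives $\|\phi\|_4\ll\lambda^{1/16+\epsilon}$. Power savings on compact surfaces were obtained by amplification in \cite{Ma2} and \cite{HH}. On the modular surface much more is known \cite{Ki,Zh}.
\item Theorem \ref{thm2} combines Poincar\'e series of the type studied by Tong and Wang \cite{TW} with an eigenfunction on the tree used by Kamber and Kaufman \cite{KK}. The primes involved are good, but ramified over $\Q$. By contrast, for Maass forms on compact congruence surfaces one Hecke operator forces equidistribution \cite{BL}.
\end{enumerate}

\section{Archimedean Localization}
\subsection{Two localized vectors}
For $E=\R$ we realize the principal series $\pi$ with parameter $\lambda$ on $L^2$ of the boundary circle. We use the angle $\beta$, measured from an endpoint of the axis of $a(y)$. The $K$-types are $e_j(\beta)=e^{ij\beta}$, and
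$$\pi(g)e_0(\beta)=P(gK,\beta)^{1/2+i\lambda},$$
where $P$ is the Poisson kernel. Fix a smooth $b\ge0$, not identically zero and supported in $[-1,1]$, and put
\begin{equation}\label{bump}
v(\beta)=\lambda^{1/4}b(\lambda^{1/2}\beta).
\end{equation}

\begin{lemma}\label{examples}
The vector \eqref{bump} is localized at a character of frequency $\lambda$. The vector $v_\ell$ is localized at a character of frequency $\ell$.
\end{lemma}
\begin{proof}
In the line model, with coordinate $x=\tan(\beta/2)$, the vector \eqref{bump} becomes $\lambda^{1/4}b_\lambda(\lambda^{1/2}x)$ with $b_\lambda$ bounded in $C_c^\infty(\R)$. Up to signs, the Lie algebra acts by
$$\partial_x,\qquad x\partial_x+\tfrac12+i\lambda,\qquad x^2\partial_x+(1+2i\lambda)x.$$
The first claim follows.

For the second, let $J_3,J_\pm$ be the usual generators of rotations and $K_3,K_\pm$ those of boosts. The operators to be considered are spanned by $J_3-\ell$, $K_3$, $\ell^{-1/2}J_\pm$ and $\ell^{-1/2}K_\pm$. Let $\xi_{j,q}$, with $j\ge\ell$ and $|q|\le j$, be the standard orthonormal basis of $\pi_\ell$, so that $v_\ell=\xi_{\ell,\ell}$. By \cite[Part II, \S2]{GMS} we have $J_3\xi_{j,q}=q\xi_{j,q}$ and
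\begin{align*}
J_\pm\xi_{j,q}&=\sqrt{(j\mp q)(j\pm q+1)}\,\xi_{j,q\pm1},\\
K_3\xi_{j,q}&=c_j\sqrt{j^2-q^2}\,\xi_{j-1,q}-c_{j+1}\sqrt{(j+1)^2-q^2}\,\xi_{j+1,q},
\end{align*}
where $|c_j|^2=(j^2-\ell^2)/(4j^2-1)$. When $j$ and $q$ are $\ell+O(1)$, the coefficients are $O(\ell^{1/2})$ in the first line and $O(1)$ in the second. Since $K_\pm=\pm[K_3,J_\pm]$, we are done.
\end{proof}

\subsection{A reproducing kernel}
Until the end of \S\ref{final}, $v$ and $\chi$ are as in Theorem \ref{thm4}. We may assume that $T$ is large. Let $\mathcal S_j$ be the Sobolev norms on unitary representations of $G$, and fix $j_0$ such that $\mathcal S_{j_0}$ dominates the supnorm on $X$. Call $f\in C_c^\infty(G)$ \emph{admissible} if it is supported on the big cell and
$$f(\bar n(x')a(y)n(x))=T^\nu\,\overline{\chi(y)}\,A(T^{1/2}x',y,T^{1/2}x),$$
where $A$ is supported in a fixed compact subset of $E\times E^\times\times E$ and $\|A\|_{C^j}\ll_jT^{O_j(\epsilon)}$ for all $j$. Write $f^*(g)=\overline{f(g^{-1})}$.

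\begin{lemma}\label{kernel}
There is $f\in C_c^\infty(G)$ such that $\int f=0$, the function $k=f*f^*$ is admissible, and $\mathcal S_{j_0}(\pi(f)v-v)\ll1$.
\end{lemma}
\begin{proof}
Let $w\in C_c^\infty(E)$ have integral $1$ and vanishing moments of orders $1,\dots,N-1$. Put $w_\delta(x)=\delta^{-\nu}w(x/\delta)$, $\delta=T^{-1/2-\epsilon}$ and $\eta=T^{-\epsilon}$. Let $f_\chi\,dg$ be the image of the measure
$$w_\delta(x')\,w_\eta(s)\overline{\chi(e^s)}\,w_\delta(x)\,dx'\,ds\,dx$$
under $(x',s,x)\mapsto\bar n(x')a(e^s)n(x)$. Then $f_\chi$ is admissible, and $\pi(f_\chi)$ is a product of three operators of norm $O(1)$. By Taylor's formula and localization, each of them moves $v$ by $O(T^{-\epsilon N})$. So $u=\pi(f_\chi)v-v$ has norm $O(T^{-\epsilon N})$. Also $\mathcal S_{2j_0}(u)\ll T^{2j_0}$. Hence
$$\mathcal S_{j_0}(u)^2\ll\|u\|\,\mathcal S_{2j_0}(u)\ll1$$
if $N$ is large enough.

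Next, $\int f_\chi=\int w_\eta(s)\overline{\chi(e^s)}\,ds$ is smaller than any power of $T$. Let $f_1$ be defined like $f_\chi$, with the same $\delta$ and $\eta$ but with the trivial character. Then $f=f_\chi-(\int f_\chi)f_1$ has integral zero and retains both properties.

Finally, $k(g)=\int f(gh)\overline{f(h)}\,dh$, and $h$ ranges over a set of measure $O(T^{-\nu})$. The coordinates of $gh$ are computed from the identity
$$n(x)\bar n(x')=\bar n\Big(\frac{x'}{1+xx'}\Big)\,a\big((1+xx')^2\big)\,n\Big(\frac x{1+xx'}\Big).$$
It shows that the group law has bounded derivatives in the rescaled coordinates $(T^{1/2}x',y,T^{1/2}x)$. It also shows that the characters in $f(gh)\overline{f(h)}$ combine to $\overline{\chi(y_g)}\,\overline{\chi(1+x_gx'_h)}{}^{\,2}$. The last factor has bounded derivatives in $T^{1/2}x_g$ and $T^{1/2}x_h'$. So $k$ is admissible.
\end{proof}

\subsection{The Weil representation}
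Let $e(\cdot)$ be a nontrivial additive character of $E$, allowed to vary in a compact set. Let $\omega$ be the Weil representation of $\SL_2(E)$ attached to $e$ and the determinant form on $M_2(E)$. For $z=\begin{pmatrix}z_1&z_2\\z_3&z_4\end{pmatrix}$ put
$$\|z\|_T=T^{-1/2}(|z_1|+|z_4|)+|z_2|+|z_3|,$$
where $|\cdot|$ is the usual absolute value. The translates $\omega(g)\Phi$ of the function below can focus, but they do not focus on average over $g$.

\begin{lemma}\label{weil}
Let $\Omega\subset\SL_2(E)$ be compact, and let
$$\Phi(z)=\overline{\chi(z_1)}{}^{\,2}A(T^{-1/2}z_1,z_2,z_3,T^{-1/2}z_4),$$
with $A$ supported in a fixed compact subset of $E^\times\times E^3$. For every $N$ there is $j$ such that, for all $z$,
$$\Big(\int_\Omega|\omega(g)\Phi(z)|^2\,dg\Big)^{1/2}\ll\|A\|_{C^j}(1+\|z\|_T)^{-N}.$$
\end{lemma}
\begin{proof}
By Fourier inversion we may suppose that $A$ is a product of a function $A_1$ of the first variable, a function $A_2$ of the last, and a function of $(z_2,z_3)$. All estimates below involve finitely many derivatives of these functions. The representation $\omega$ is the tensor product of the Weil representations of two hyperbolic planes. In the variables $(z_2,z_3)$ the set $\Omega$ acts equicontinuously on the Schwartz space, so we may discard that factor.

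In the variables $(z_1,z_4)$, a partial Fourier transform turns $\omega$ into the linear action on row vectors. Put $z_1=T^{1/2}p$ and $z_4=T^{1/2}q$. Up to a unimodular constant, the quantity to be estimated is then
$$I(g)=T^\nu\int_E\overline{\chi(x)}{}^{\,2}A_1(x)\hat A_2(Ty)\,e(-Tq\xi)\,d\xi,\qquad(x,y)=(p,\xi)g.$$
Write $g=\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}$ and $\mu=|\delta|+T^{-1}$. Fix $c_0>0$ such that $|\gamma|\asymp1$ whenever $g\in\Omega$ and $|\delta|<c_0$. Since $p=x\delta-y\gamma$, taking absolute values gives
\begin{equation}\label{trivial}
I(g)\ll\mu^{-\nu}(1+|p|)^{-N}.
\end{equation}

Each $\xi$-derivative of the amplitude $A_1(x)\hat A_2(Ty)$ costs a factor $O(T\mu)$. The gradient of the phase is the sum of a vector of length $\asymp T|\gamma|$ and one of length $\asymp T|q|$. Its higher derivatives are $O(T)$. Thus each integration by parts improves \eqref{trivial} by a factor $\mu/|q|$ if $|q|$ exceeds a large constant. It improves it by a factor $\mu$ if $|q|$ is below a small constant and $|\delta|<c_0$. In both cases
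$$I(g)\ll(1+|p|+|q|)^{-N}.$$
If $|q|\ll1$ and $|\delta|\ge c_0$, this follows directly from \eqref{trivial}.

There remains the case $|q|\asymp1$, $|\delta|<c_0$. Here $dg\asymp d\alpha\,d\gamma\,d\delta$. Taking $x$ as the variable,
$$|I(g)|\asymp T^\nu\Big|\int_E\overline{\chi(x)}{}^{\,2}A_1(x)\hat A_2\Big(\frac{T(x\delta-p)}\gamma\Big)e\Big(-\frac{Tqx}\gamma\Big)dx\Big|.$$
For $|\gamma|\asymp1$ we may write $\hat A_2(t/\gamma)=\int_EA_3(t,\sigma)e(\sigma\gamma)\,d\sigma$ with $A_3$ Schwartz. Minkowski's inequality in $\sigma$ and Plancherel's theorem in $1/\gamma$ give
$$\int|I(g)|^2\,d\gamma\ll T^\nu\int_E|A_1(x)|^2(1+T|x\delta-p|)^{-2N-3}\,dx.$$
As $|x|\asymp1$, the integral of the right side over $|\delta|<c_0$ is $O((1+|p|)^{-2N})$.
\end{proof}

\section{The Theta Function}
Fix $x$ in a compact set of representatives for $X$. Let $\Pi$ run over the irreducible automorphic representations of $\G(\A)$ with $\Pi^U\ne0$. With $f$ as in Lemma \ref{kernel}, define
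$$a_\Pi=\sum_\varphi|R(f)\varphi(x)|^2=\sum_\varphi R(k)\varphi(x)\overline{\varphi(x)},$$
where $\varphi$ runs over an orthonormal basis of $\Pi^U$ and $R$ is right translation. Since $\int f=0$, we have $a_\Pi=0$ if $\Pi$ is one-dimensional. We discard these $\Pi$. The others have distinct cuspidal Jacquet--Langlands lifts $\Pi'$ to $\PGL_2(\A)$, whose conductors at the finite places are bounded \cite{JL}.

\subsection{Construction}
Let $\N$ be the reduced norm, and let $e$ now denote a nontrivial character of $F\backslash\A$. We use Waldspurger's extension \cite{Wa} of the Weil representation to $\GL_2(\A)$. It acts on functions $\Phi(z,u)$ on $B_\A\times\A^\times$ which are Schwartz in $z$, and smooth and compactly supported in $u$. For each $u$, the group $\SL_2(\A)$ acts by the Weil representation of the form $u\N$. Moreover,
\begin{align*}
\omega(n(b))\Phi(z,u)&=e(bu\N(z))\,\Phi(z,u),\\
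\omega(a(y))\Phi(z,u)&=|y|_\A\,\Phi(yz,u/y),\\
\omega(\diag(s,s))\Phi(z,u)&=\Phi(sz,u/s^2).
\end{align*}
The function
\begin{equation}\label{theta}
\Theta(g)=\int_{F^\times\backslash\A^\times}\ \sum_{u\in F^\times}\sum_{\gamma\in B}\omega(sg)\Phi(x^{-1}\gamma x,u)\,d^\times s
\end{equation}
is smooth on $\PGL_2(F)\backslash\PGL_2(\A)$. When $\det g$ lies in a compact set, the support of $\Phi$ restricts $s$ to a compact set of representatives and $u$ to a finite set.

Let $\Sigma$ be a finite set of places which contains the archimedean ones, and outside which the primes are good and $e$ is unramified. For $v\notin\Sigma$ let $\Phi_v$ be the indicator function of $M_2(\mathcal O_v)\times\mathcal O_v^\times$. For $v\in\Sigma$ put
$$\Phi_v(z,u)=k_v(z)\,w_v(u\N(z))\,\rho_v(u),$$
extended by zero where $\N(z)=0$. The factors are chosen as follows.
\begin{itemize}
\item $\rho_v\in C_c^\infty(F_v^\times)$ is fixed, with $\int\rho_v(c/s^2)\,d^\times s=1$ for every $c\in F_v^\times$. This is possible because there are finitely many square classes.
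\item For $v\ne v_0$, $k_v$ is the indicator function of $U_v$ divided by its volume, and $w_v\in C_c^\infty(F_v^\times)$ is fixed and nonzero.
\item $k_{v_0}=k$, extended by zero to $\PGL_2(E)$, and $w_{v_0}(y)=\overline{\chi(y)}w_0(y/T)$ with $w_0\in C_c^\infty(E^\times)$ fixed and nonzero.
\end{itemize}
The big cell coordinates of a matrix $z$ are $x'=z_3/z_1$, $y=z_1^2/\det z$ and $x=z_2/z_1$. As $k$ is admissible, it follows that
\begin{equation}\label{shape}
T^{-\nu}\Phi_{v_0}(\cdot,u)\text{ is as in Lemma \ref{weil}, with }\|A\|_{C^j}\ll_jT^{O_j(\epsilon)}.
\end{equation}

\subsection{Spectral expansion}
\begin{lemma}\label{spectral}
The function $\Theta$ is cuspidal and square-integrable, and
$$\|\Theta\|_2^2\asymp T^{2\nu}\sum_\Pi a_\Pi^2\,L^\Sigma(1,\Pi',\Ad).$$
\end{lemma}
\begin{proof}
At $g=n(b)a(y)$ the terms $\gamma=0$ in \eqref{theta} vanish, and every other $\gamma$ is invertible. Collecting the terms with $u\N(\gamma)=\xi$ and unfolding the integral, we find
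$$\Theta(n(b)a(y))=\sum_{\xi\in F^\times}W(\xi y)e(\xi b),\qquad W(y)=|y|_\A\sum_{\gamma\in\G(F)}k_y(x^{-1}\gamma x),$$
where
$$k_y(h)=\int_{\A^\times}\Phi\big(sh,y/\N(sh)\big)\,d^\times s.$$
The function $k_y$ is a product of local factors. For $v\in\Sigma$ the factor is $w_v(y_v)k_v$. For $v\notin\Sigma$ it is the kernel of the Hecke operator formed from the integral matrices with determinant in $y_v\mathcal O_v^\times$. The eigenvalue of this operator on $\Pi$, multiplied by $|y_v|_v$, is the value at $a(y_v)$ of the normalized spherical Whittaker function $W_{\Pi,v}$. The pre-trace formula therefore gives $W=c\sum_\Pi a_\Pi W_\Pi$, where $c>0$ depends only on the measures and
$$W_\Pi(y)=\prod_{v\in\Sigma}|y_v|_v\,w_v(y_v)\prod_{v\notin\Sigma}W_{\Pi,v}(a(y_v)).$$

The Kirillov model of $\Pi'_v$ contains $C_c^\infty(F_v^\times)$. So there is a smooth $\varphi_\Pi\in\Pi'$ whose Whittaker function at $a(y)$ is $W_\Pi(y)$. By Rankin--Selberg theory (see \cite[\S2.2]{MV}),
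$$\|\varphi_\Pi\|_2^2\asymp L^\Sigma(1,\Pi',\Ad)\prod_{v\in\Sigma}\int|y|_v^2|w_v(y)|^2d^\times y\asymp T^{2\nu}L^\Sigma(1,\Pi',\Ad).$$

The $\varphi_\Pi$ have bounded level. Their Sobolev norms grow polynomially with the Casimir eigenvalues of $\Pi$, because the Lie algebra acts on the Kirillov model by differential operators which depend linearly on these eigenvalues. Since $f$ is smooth, $\sum a_\Pi$ still converges when weighted by any polynomial in the same eigenvalues. Hence $c\sum a_\Pi\varphi_\Pi$ converges in $L^2$ and locally uniformly.

This sum agrees with $\Theta$ on the upper triangular subgroup of $\PGL_2(\A)$. That subgroup has dense image in $\PGL_2(F)\backslash\PGL_2(\A)$, by weak approximation on the projective line. So $\Theta=c\sum a_\Pi\varphi_\Pi$, and the terms are orthogonal.
\end{proof}

\section{Counting and Bounds}
\subsection{Pairs of equal norm in a tube}
Fix a lattice $\Lambda\subset B$. For $Y,Z\ge1$ let $\mathcal R(Y,Z)$ be the set of $\gamma\in\Lambda$ which have size at most $Z$ at the archimedean places other than $v_0$, and for which $z=(x^{-1}\gamma x)_{v_0}$ satisfies
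$$|z_1|,|z_4|\le YZ,\qquad|z_2|,|z_3|\le Z.$$

\begin{lemma}\label{count}
The number of pairs $\gamma_1,\gamma_2\in\mathcal R(Y,Z)$ with $\N(\gamma_1)=\N(\gamma_2)$ is $O(Y^{2\nu+\epsilon}Z^{O(1)})$, uniformly in $x$.
\end{lemma}
\begin{proof}
We suppress factors $Z^{O(1)}$. Write $\gamma=\tau+\alpha$, with $\tau\in F$ and $\alpha$ of trace zero. Both lie in fixed lattices. At $v_0$ the matrix $x^{-1}\alpha x$ has diagonal entries $\pm\sigma$ with $|\sigma|\le YZ$, and its other entries are at most $Z$. So there are $O(Y^\nu)$ possible values of $\tau$, and $O(Y^\nu)$ possible values of $\alpha$. The equation to be solved is
$$(\tau_1-\tau_2)(\tau_1+\tau_2)=\N(\alpha_2)-\N(\alpha_1).$$

Suppose that the right side is nonzero. There are $O(Y^{2\nu})$ choices of $\alpha_1,\alpha_2$. By the divisor bound, each leaves $O(Y^\epsilon)$ choices for the ideal generated by $\tau_1-\tau_2$. Such an ideal has $O(Y^\epsilon)$ generators of the permitted size. This gives $O(Y^{2\nu+2\epsilon})$ pairs.

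Suppose that the right side is zero. Then $\tau_2=\pm\tau_1$. At $v_0$ we have $\N(\alpha)=-\sigma^2-z_2z_3$, so $\sigma_2^2=\sigma_1^2+O(Z^2)$ and $\sigma_2=\pm\sigma_1+O(Z)$. Thus each of the $O(Y^{2\nu})$ choices of $\gamma_1$ leaves $Z^{O(1)}$ choices of $\gamma_2$.
\end{proof}

\subsection{Final Bound}\label{final}
\begin{lemma}\label{moment}
Uniformly in $x$, we have $\sum_\Pi a_\Pi^2\,L^\Sigma(1,\Pi',\Ad)\ll T^{\nu+O(\epsilon)}$.
\end{lemma}
\begin{proof}
By Lemma \ref{spectral} it suffices to show that $\|\Theta\|_2^2\ll T^{3\nu+O(\epsilon)}$. For real $t\ge1$, place $h_t=\diag(t,t^{-1})$ at $v_0$. Reduction theory provides a compact $\Omega\subset\SL_2(E)$, and a compact $\Omega'\subset\GL_2(\A)$ whose elements are diagonal at $v_0$, such that
$$\|\Theta\|_2^2\ll\sup_{\kappa\in\Omega'}\int_1^\infty\int_\Omega\int_{F\backslash\A}|\Theta(n(b)h_tg\kappa)|^2\,db\,dg\,\frac{dt}{t^{2\nu+1}}.$$

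We apply Parseval's identity in $b$. The zeroth coefficient vanishes by cuspidality. In the other coefficients we use Cauchy--Schwarz to fix $s$ and $u$. For $\Phi'=\omega(s\kappa)\Phi(\cdot,u)$ the following hold uniformly:
\begin{itemize}
\item its finite part is bounded and supported in a fixed compact set, which confines $\gamma$ to a fixed lattice $\Lambda$;
\item its factors at the archimedean places $v\ne v_0$ lie in a bounded subset of the Schwartz space;
\item its factor at $v_0$ still satisfies \eqref{shape}.
\end{itemize}
The operator $\omega(h_t)$ multiplies by $t^{2\nu}$ and dilates the variable at $v_0$ by $t$. Put
$$Z_t(\gamma)=1+t\|(x^{-1}\gamma x)_{v_0}\|_T+\sum_{v\mid\infty,\ v\ne v_0}\|\gamma_v\|.$$
Minkowski's inequality in $L^2(\Omega)$ and Lemma \ref{weil} now give, for any fixed $N$,
$$\|\Theta\|_2^2\ll T^{2\nu+O(\epsilon)}\int_1^\infty t^{2\nu}\sum_{\xi\in F^\times}\Big(\sum_{\substack{\gamma\in\Lambda\\\N(\gamma)=\xi}}Z_t(\gamma)^{-N}\Big)^2\frac{dt}t.$$

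We split the inner sum into dyadic ranges $Z/2<Z_t(\gamma)\le Z$. Such $\gamma$ lie in $\mathcal R(1+T^{1/2}/t,Z)$. Their norm is nonzero, is $O(TZ^2/t^2)$ at $v_0$, and is $O(Z^2)$ at the other archimedean places. By the product formula the range is empty unless $t\ll T^{1/2}Z^{O(1)}$. By Lemma \ref{count}, the range contributes at most
$$Z^{O(1)-2N}\int_{1\le t\ll T^{1/2}Z^{O(1)}}t^{2\nu}(1+T^{1/2}/t)^{2\nu+\epsilon}\,\frac{dt}t\ll T^{\nu+\epsilon}Z^{O(1)-2N}$$
to the integral. We take $N$ large in terms of $F$ and sum over $Z$ by Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
The space $\E$ has a basis of isometries $\iota_1,\dots,\iota_m$ with orthogonal images, each image lying in a single $\Pi$. The isometries in $\E$ are the $\sum c_i\iota_i$ with $\sum|c_i|^2=1$. Hence, for every smooth $w\in\pi$,
\begin{equation}\label{bergman}
\max_\iota|\iota(w)(x)|^2=\sum_{i=1}^m|\iota_i(w)(x)|^2.
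\end{equation}
Integrating over $X$ gives
\begin{equation}\label{lower}
\max_\iota\|\iota(w)\|_\infty\ge m^{1/2}\|w\|.
\end{equation}

For the upper bound, Lemma \ref{kernel} lets us replace $v$ by $\pi(f)v$ at a cost of $O(1)$. Let $\mathcal F$ be the set of those $\Pi$ which contain the image of some $\iota_i$. Then $|\mathcal F|\le m$. The $\iota_i(v)$ are orthogonal and have bounded norm, so
$$\sum_i|\iota_i(\pi(f)v)(x)|^2\ll\sum_{\Pi\in\mathcal F}a_\Pi\le m^{1/2}\Big(\sum_{\Pi\in\mathcal F}a_\Pi^2\Big)^{1/2}.$$
As $v$ is localized, the Casimir eigenvalues of $\pi$ are $O(T^2/\|v\|)$. We may assume that $\|v\|\ge T^{-2j_0}$, since otherwise $\mathcal S_{j_0}(v)\ll1$. So the analytic conductor of $\Pi'$ is $T^{O(1)}$ for $\Pi\in\mathcal F$. By Hoffstein--Lockhart (\cite{HL}; see \cite[\S2.2]{MV} for number fields), $L^\Sigma(1,\Pi',\Ad)\gg T^{-\epsilon}$. Lemma \ref{moment} now bounds the last display by $m^{1/2}T^{\nu/2+O(\epsilon)}$, and \eqref{bergman} completes the proof.
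\end{proof}

We record one more consequence of localization. Let $H$ generate the geodesic flow $a(e^s)$, $s\in\R$. Put $\psi=\iota(v)$ and $\psi'=\iota((H-d\chi(H))v)$. Then $\psi'$ also comes from a localized vector. Sobolev's inequality for $s\mapsto\overline{\chi(e^s)}\psi(xa(e^s))$ gives
\begin{equation}\label{flow}
|\psi(x)|^2\ll\int_0^1D(xa(e^s))\,ds,\qquad D=|\psi|^2+|\psi'|^2,\qquad\|D\|_1\ll1.
\end{equation}

\subsection{Three-manifolds}
\begin{proof}[Proof of Theorem \ref{thm1}]
Fu \cite{Fu} proved that, over an imaginary quadratic field, the space of cohomological cusp forms of fixed level and archimedean type $\pi_\ell$ has dimension $O(\ell)$. By the Jacquet--Langlands correspondence, and since $\dim(\Pi^{v_0})^U$ is bounded in terms of $U$, the multiplicity of $\pi_\ell$ in $L^2(X)$ is $O(\ell)$. We apply Lemma \ref{examples} and Theorem \ref{thm4} with $\P=\emptyset$, $T=\ell$ and $\nu=2$. This gives
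$$\|\psi\|_\infty,\ \|\psi'\|_\infty\ll\ell^{3/4+\epsilon}.$$

The X-ray transform on $\R^3$ is bounded from $L^2$ to $L^4$ \cite{Ch}. In the Klein model geodesics are straight lines, and on compact sets the hyperbolic and Euclidean measures are comparable. So for $h\ge0$ on $M$, the function $\tilde h(x)=\int_0^1h(xa(e^{-s}))\,ds$ on $X$ satisfies $\|\tilde h\|_4\ll\|h\|_2$. By \eqref{flow},
$$\int_Mh\Psi^2=\int_Xh|\psi|^2\ll\int_X\tilde hD\ll\|h\|_2\,\|D\|_1^{3/4}\|D\|_\infty^{1/4}.$$
Hence $\|\Psi\|_4^2\ll\ell^{3/8+\epsilon}$.
\end{proof}

\subsection{Surfaces}
\begin{proof}[Proof of Theorem \ref{thm3}]
The unit vectors of the eigenspace are the $\phi=\iota(e_0)$, with $\iota\in\E$ an isometry. Let $\psi=\iota(v)$, with $v$ as in \eqref{bump}. By Theorem \ref{thm4},
$$\|\psi\|_\infty\ll S:=(m\lambda)^{1/4}\lambda^\epsilon.$$
We work in a bounded region of the universal cover.

We first compare $\phi$ with $\psi$ on a disc $\mathcal D$ about the origin of radius $r=c\lambda^{-1/2}$, where $c$ is a small constant. We have
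$$\phi(xg)=\sum_j\langle\pi(g)e_0,e_j\rangle\,\iota(e_j)(x),$$
and the terms are orthogonal on $\mathcal D$. For $gK\in\mathcal D$ the $\beta$-derivatives of $\lambda\log P(gK,\beta)$ are $O(c\lambda^{1/2})$. So the terms with $|j|>\lambda^{1/2}$ are negligible, by integration by parts.

Let $\eta$ be a smooth majorant of $\mathcal D$ at scale $r$. The $z$-gradient of $\log(P(z,\beta)/P(z,\beta'))$ has length $\asymp|\beta-\beta'|$, and its higher derivatives are $O(|\beta-\beta'|)$. Therefore
$$\int\eta(z)P(z,\beta)^{1/2+i\lambda}P(z,\beta')^{1/2-i\lambda}\,dz\ll r^2(1+\lambda r|\beta-\beta'|)^{-2}.$$
Schur's test gives $\int_{\mathcal D}|\langle\pi(g)e_0,e_j\rangle|^2\ll r/\lambda$. Also $|\langle v,e_j\rangle|\gg\lambda^{-1/4}$ for $|j|\le\lambda^{1/2}$. By Parseval's identity on $K$,
\begin{equation}\label{disc}
r^{-2}\int_{x\mathcal D}|\phi|^2\ll\int_K|\psi(xk)|^2\,dk+\lambda^{-1}.
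\end{equation}

Let $\varrho=\lambda^{-1/2+\epsilon}$, and let $\mathcal T_\varrho$ be the $\varrho$-neighbourhood of a geodesic segment of length one. Averaging \eqref{disc}, we bound $\int_{\mathcal T_\varrho}|\phi|^2$ by $O(\lambda^{-1})$ plus a constant times the integral of $|\psi|^2$ over the unit vectors based in $\mathcal T_{2\varrho}$. Let $\rho$ be the signed distance to the complete geodesic, and $\dot\rho$ its derivative along the geodesic flow.

The vectors with $|\dot\rho|<1/S$ form a set of measure $O(\varrho/S)$, so they contribute $O(\varrho S)$. Along any other geodesic $\rho$ has at most one critical point. Hence an orbit spends time $O(\varrho S)$ in the set where $|\rho|\le2\varrho$ and $|\dot\rho|\ge1/S$. By \eqref{flow} this set also contributes $O(\varrho S)$. Thus
$$\varrho^{-1}\int_{\mathcal T_\varrho}|\phi|^2\ll S.$$
Blair and Sogge \cite[Theorem 1.1]{BS} proved that normalized eigenfunctions on a compact surface satisfy
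$$\|\phi\|_4\ll\lambda^{\epsilon/4}\Big(\sup_{\mathcal T_\varrho}\varrho^{-1}\int_{\mathcal T_\varrho}|\phi|^2\Big)^{1/4}.$$
We apply this on a smooth finite cover of $M$ and obtain $\|\phi\|_4\ll(m\lambda)^{1/16}\lambda^\epsilon$. This is the upper bound.

For the lower bound, let $\mathcal T$ be the tube of length $c$ and width $c\lambda^{-1/2}$ about the axis of $a(y)$, centred at the origin. For $gK\in\mathcal T$ the phase $\lambda\log P(gK,\beta)$ varies by $O(c)$ on the support of $v$. So $|\langle\pi(g)e_0,v\rangle|\gg\lambda^{-1/4}$ there. For a suitable function $\zeta$ of modulus one, the vector $w=\int_{\mathcal T}\zeta(g)\pi(g)e_0\,dg$ therefore satisfies
$$\|w\|\gg|\langle w,v\rangle|\gg\lambda^{-3/4}.$$
By \eqref{lower} and H\"older's inequality, there are $\iota$ and $x$ with
$$m^{1/2}\lambda^{-3/4}\ll|\iota(w)(x)|\le\int_{x\mathcal T}|\phi|\ll\lambda^{-3/8}\|\phi\|_4.$$
This is the lower bound.
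\end{proof}

\section{Large Eigenfunctions of Finitely Many Hecke Operators}
\subsection{An eigenfunction on the tree}
Let $F$ be a quadratic field with at least $r$ ramified primes, and let $\P$ consist of $r$ of them. Let $B=B_0\otimes F$, where $B_0$ is a quaternion division algebra over $\Q$ which splits at the primes $p$ below $\P$. Put $\bH=B_0^\times/\Q^\times$ and $H_\infty=\bH(\R)$. The groups $\bH(\Q)\subset\G(F)$ and $H_\infty\subset\G(F\otimes\R)$ are the fixed points of Galois conjugation. Hence
\begin{equation}\label{stab}
\G(F)\cap H_\infty=\bH(\Q).
\end{equation}

Choose an even quadratic Dirichlet character $\eta$ with $\eta(p)=-1$ for all $p$ below $\P$. Through the reduced norm it defines a character of $\bH(\A_{\Q,f})$ which is trivial on $\bH(\Q)$. Choose $U\subset\G(\A_f)$ with $U_\p=\PGL_2(\mathcal O_\p)$ for $\p\in\P$, and so small at finitely many other primes that $\eta$ is trivial on $\bH(\A_{\Q,f})\cap U$. Define $\varphi$ on $\G(\A_f)$ by
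$$\varphi(hu)=\eta(h)\qquad(h\in\bH(\A_{\Q,f}),\ u\in U),$$
and by $\varphi=0$ elsewhere.

\begin{lemma}\label{tree}
We have $T(\p)\varphi=0$ for all $\p\in\P$.
\end{lemma}
\begin{proof}
The tree of $\PGL_2(\Q_p)$ embeds in that of $\PGL_2(F_\p)$, each edge becoming a path of length two. The factor of $\varphi$ at $\p$ is supported on the vertices of the smaller tree, and it takes opposite values at the two ends of each edge. Both trees have degree $p+1$. So every neighbour of a vertex in the support is the midpoint of such an edge. At a midpoint exactly two terms of $T(\p)\varphi$ are nonzero, and they cancel.
\end{proof}

For a left $H_\infty$-invariant function $Y$ on $\G(F\otimes\R)$, put
\begin{equation}\label{poincare}
\psi(g)=\sum_{\gamma\in\bH(\Q)\backslash\G(F)}Y(\gamma g_\infty)\,\varphi(\gamma g_f).
\end{equation}
When it converges absolutely, this is a function on $\G(F)\backslash\G(\A)/U$ which is annihilated by $T(\p)$ for every $\p\in\P$.

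\subsection{Proof of Theorem \ref{thm2}}
\begin{proof}[Proof of (1)]
Take $F$ imaginary. Take $B_0$ indefinite and ramified at exactly two primes, both split in $F$, so that $B$ is a division algebra. The group $G$ acts on Minkowski space with the form $x_1^2+x_2^2+x_3^2-x_0^2$. We choose coordinates so that $K=\SO(3)$, and $a(y)$ acts by boosts along and rotations about the $x_3$-axis. Planes in hyperbolic space correspond to pairs $\pm x$ of vectors on which the form equals $1$. The group $H_\infty\cong\PGL_2(\R)$ is the stabilizer of one such pair $\pm x^\circ$. For even $\ell\ge2$ put
$$Y(g)=Y_\ell(g^{-1}x^\circ),\qquad Y_\ell(x)=\frac{(x_1+ix_2)^\ell}{(x_1^2+x_2^2+x_3^2)^{\ell+1/2}}.$$

The function $Y_\ell$ is a highest weight vector in the $K$-type of dimension $2\ell+1$. It is harmonic in $(x_1,x_2,x_3)$, so it solves the wave equation. On solutions of the wave equation which are homogeneous of degree $s$, one Casimir operator of $G$ acts by zero and the other by $s(s+2)$. Here $s=-\ell-1$, which gives the same value as $s=\ell-1$. So $Y$ has the infinitesimal character of $\Sym^{\ell-1}\otimes\overline{\Sym}{}^{\ell-1}$. The only irreducible unitary representation with this infinitesimal character is $\pi_\ell$. Moreover,
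\begin{equation}\label{decay}
|Y(g)|=(\sin\vartheta)^\ell(\cosh t)^{-\ell-1},
\end{equation}
where $t$ is the distance from $gK$ to the plane of $x^\circ$, and $\vartheta$ is the angle between the axis of the frame $g$ and the geodesic through $gK$ perpendicular to that plane.

Since $\bH(\Q)\backslash\bH(\A_\Q)$ is compact, its image in $X$ is a finite union of compact $H_\infty$-orbits. These determine a finite union of closed totally geodesic surfaces in $M$. For fixed $g_f$, the nonzero terms of \eqref{poincare} are indexed by the planes lying over these surfaces, and by \eqref{stab} each plane occurs once. The number of planes within distance $t$ of a point is $O(e^{2t})$. So the series converges, together with its derivatives, and $\psi$ is a form of weight $\ell$.

On a compact fundamental domain, \eqref{decay} shows that a fixed finite set of terms accounts for $\psi$ up to an error exponentially small in $\ell$. Each of these terms is at most $1$, has squared $L^2$-norm $O(1/\ell)$, and is exponentially small away from its plane. Now take a small ball centred on one of the planes, whose closure meets no other. Over this ball \eqref{decay} gives $\sup|\psi|\gg1$ and $\int|\psi|^2\gg1/\ell$. Thus $\|\psi\|_\infty\asymp1$ and $\|\psi\|_2\asymp\ell^{-1/2}$. Normalizing $\psi$ proves the claim.
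\end{proof}

\begin{proof}[Proof of (2)]
Take $F$ real and $B_0$ definite. Then $\G(F\otimes\R)=\SO(3)\times\SO(3)$, and $H_\infty$ is the diagonal. The space $\G(F)\backslash\G(\A)/H_\infty U$ is a finite union of finite quotients of $\SO(3)=S^3/\{\pm1\}$. Let $Y(g_1,g_2)$ be the value at $g_1^{-1}g_2$ of the irreducible character of degree $2\ell+1$.

The sum \eqref{poincare} is now finite, and it is a Laplace eigenfunction of frequency $\lambda\asymp\ell$. By \eqref{stab}, its terms are, up to sign, translates of this character centred at distinct points, which do not depend on $\ell$. The character has $L^2$-norm $1$, equals $2\ell+1$ at the identity, and stays bounded at any other fixed point. Hence $\|\psi\|_2\ll1$ and $\|\psi\|_\infty\gg\lambda$.
\end{proof}

\end{document}
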